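\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\fm}{\mathfrak m}
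\newcommand{\fp}{\mathfrak p}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rev}{rev}

\title{Chen's Theorem for Reversed Primes in Large Bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a base $b\ge2$, let $\rev_b(n)$ be the integer obtained by writing the
digits of $n$ in the opposite order. We prove that, for all but finitely many
$b$, there are infinitely many primes $p$ such that $\rev_b(p)$ has at most
two prime factors. The proof treats many bases at once. Using a positive
definite majorant for the Fourier transform of the reversal, we show that
sieve weights evaluated at reversals in widely separated bases are
independent. A second-moment argument with Maynard--Tao weights then gives
level of distribution $1/2$ on average over the bases.
\end{abstract}

\tableofcontents

\section{Introduction}

Chen's theorem that $p+2$ has at most two prime factors for infinitely many
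primes $p$ \cite{Chen} is the model for what sieve methods can achieve in a
binary problem about primes. It rests on the Bombieri--Vinogradov theorem, and
hence on multiplicative characters. Questions about the digits of primes call
for different tools. These were developed by Mauduit and Rivat for the sum of
digits \cite{MR}, by Bourgain for prescribed digits \cite{Bourgain}, and by
Maynard for missing digits \cite{MayInv,MayIMRN}.

In this paper we prove an analogue of Chen's theorem for a binary problem
about digits. If $n=\sum_{t<k}a_tb^t$ has exactly $k$ digits in base $b$, put
\[
 \rev_b(n):=\sum_{t<k}a_tb^{k-1-t}.
\]
A prime $p$ is called reversible if $\rev_b(p)$ is also prime. It is
conjectured that every base has infinitely many reversible primes; see for
instance \cite[Conjecture~1.1]{CJ}. This is open in every base.

Dartyge, Martin, Rivat, Shparlinski, and Swaenepoel \cite{DMRSS} bounded the
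number of binary reversible primes from above, and showed that $n$ and
$\rev_2(n)$ infinitely often both have at most eight prime factors. Bhowmik
and Suzuki \cite{BS1,BS2} proved a Siegel--Walfisz theorem for reversed
primes. Results of this type were applied to squarefree reversals by
Chourasiya and Johnston \cite{CJ} and to additive problems by Harm and
Johnston \cite{HJ}. Almost prime palindromes were found by Col \cite{Col} and
by Tuxanidy and Panario \cite{TP}.

The work closest to ours is that of Dartyge, Rivat, and Swaenepoel
\cite{DRS}, who proved the analogue of R\'enyi's theorem. They showed that
reversed primes have a positive level of distribution in every base. They
deduced that, for large $k$, there are $\gg_b b^k/k^2$ primes with $k$ digits
whose reversal has at most $\Omega_b$ prime factors. Their values include
$\Omega_2=228$ and $\Omega_{10}=1378$, and their bound for large $b$ is about
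$538\,b^2$. We reduce the number of prime factors to two in all large bases.

Let $\pi_b^*(x)$ be the number of primes $p\le x$ such that $\rev_b(p)$ is
either a prime or a product of two primes exceeding $p^{1/10}$.

\begin{theorem}[Chen's theorem for reversed primes]\label{thm:main}
There is a constant $b_0$ such that, for every base $b\ge b_0$, infinitely
many primes $p$ have a reversal $\rev_b(p)$ with at most two prime factors.
More precisely,
\[
 \limsup_{x\to\infty}\frac{\log\pi_b^*(x)}{\log x}=1 .
\]
\end{theorem}

We deduce this from a statement about finitely many bases at a common scale.

\begin{definition}[Adapted scales]
A real number $X$ is adapted to the base $b$ if
$b^{k-1}\le X\le\frac43b^{k-1}$ for some positive integer $k$.
\end{definition}

\begin{theorem}[One base out of $K$]\label{thm:finite}
There are an integer $K$ and a function $\mathcal B:\mathbb N\to\mathbb N$
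with the following property. Suppose that $b_1\ge\mathcal B(1)$ and
$b_{j+1}\ge\mathcal B(b_j)$ for $1\le j<K$. Then
\[
 \max_{1\le j\le K}\pi^*_{b_j}(2X)\ge X^{1-o(1)}
\]
as $X\to\infty$ through numbers adapted to all of $b_1,\dots,b_K$.
\end{theorem}

\begin{remark}
The passage from Theorem~\ref{thm:finite} to Theorem~\ref{thm:main} is by
contradiction, so $b_0$ is ineffective. In particular we prove nothing about
base $10$. Unlike \cite{DRS}, we also obtain the primes only for infinitely
many lengths $k$, rather than for all large $k$.
\end{remark}

The main difficulty is that Chen's sieve needs level of distribution close to
$1/2$, and we cannot prove this for reversed primes in any single base. Let
$Z_j(x)$ be a sieve weight of level almost $X^{1/2}$, evaluated at
$\rev_{b_j}(x)$. We never estimate $\sum_pZ_j(p)$ for an individual $j$.
Instead we show that $Z_1+\dots+Z_K$ is close to a constant for most $x$, with
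respect to a sieve majorant of the primes. The variance involves only divisor
sums whose levels have product less than $X$. Since each $Z_j$ lives on a set
of density about $1/\log X$, such concentration requires a change of measure.
This is supplied by the weights of Maynard and Tao \cite{MayGaps}, under which
the expected number of nonzero $Z_j$ tends to infinity with $K$. Second moments
with these weights were used by Banks, Freiberg, and Maynard \cite{BFM} to
study prime gaps, and Merikoski \cite{Mer} combined them with Chen's sieve to
bound prime pairs from above.

To compute the variance we need reversals in different bases to be
independent. We majorize the Dirichlet kernel by a positive definite function
which equals $1$ at the origin. This turns $L^1$ estimates for Fourier
transforms into applications of the divisor bound. Every base $b$ then offers
a gain $X^{-c(b)}$ and costs at most $X^{O(\log\log b/\log b)}$. We never pay
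the cost in the base that supplies the gain, and the later bases are chosen so
large that their costs are smaller than this gain.

Section~\ref{sec:prelim} introduces the majorants and lists the results that
we quote. Section~\ref{sec:one} treats the reversal in one base, and
Section~\ref{sec:several} proves independence in several bases. The
second-moment argument is in Section~\ref{sec:level}, and
Section~\ref{sec:chen} completes the proofs. The appendices contain a hybrid
estimate involving two bases and the evaluation of the sieve constant.

\section{Preliminaries}\label{sec:prelim}

We write $e(t)=\exp(2\pi it)$ and $\T=\mathbb R/\Z$, and $\|t\|$ is the
distance from $t$ to $\Z$. For summable $F:\Z\to\mathbb C$ put
$\widehat F(\theta)=\sum_xF(x)e(-\theta x)$. The bases and the constants
$\eps,\kappa,K,\tau,A$ below are fixed while $X\to\infty$, and terms $o(1)$
may depend on them. Implied constants are absolute except as shown by
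subscripts. A quantity is \emph{negligible} if its modulus is at most
$X^{1-c}$ for some fixed $c>0$ and all large $X$. Throughout,
\[
 I:=[X,3X/2)\cap\Z,\qquad 0<\eps\le1/100,\qquad 0<\tau\le1 .
\]
A \emph{divisor sum of level $D$}, where $1\le D\le X$, is a real function
$\nu(x)=\sum_{d\le D}\lambda_d\one_{d\mid x}$ with $|\lambda_d|\le X^{o(1)}$.
Its mean is $\overline\nu=\sum_d\lambda_d/d$. Its Fourier coefficient at a
reduced fraction $a/q$ is $\widetilde\nu(q)=\sum_{q\mid d}\lambda_d/d$.

\subsection{Fourier majorants}

\begin{definition}[Majorant classes]
For functions on $\Z$, write $F\preceq F^+$ if $F^+\ge0$ and there are finite
measures $\fm,\fm^+$ on $\T$ such that
\[
 F(x)=\int e(\theta x)\,d\fm(\theta),\qquad
 F^+(x)=\int e(\theta x)\,d\fm^+(\theta),\qquad |\fm|\le\fm^+ .
\]
Let $\Delta\ge1$, and let $\varpi$ be a function on $\Z$, possibly constant,
with $0\le\varpi\le X^{o(1)}\Delta$. We write $F\in\cC(\varpi,\Delta)$ if
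\[
 F\preceq F^+\le X^{o(1)}(\varpi+E)
 \quad\text{for some $E\ge0$ with }\sum_xE(x)\le\Delta .
\]
\end{definition}

For example, a divisor sum of level $D$ satisfies
\begin{equation}\label{eq:divmaj}
 \nu\preceq X^{o(1)}\mathsf d_D,\qquad
 \mathsf d_D(x):=\#\{d\le D:d\mid x\},
\end{equation}
and so does any part of its Fourier expansion.

\begin{lemma}[Basic properties]\label{lem:basic}
\leavevmode
\begin{enumerate}
\item[(i)] If $F_i\in\cC(\varpi_i,\Delta_i)$ for $i=1,2$, then
$F_1F_2\in\cC(\varpi_1\varpi_2,\Delta_1\Delta_2)$.
\item[(ii)] If $F\in\cC(\varpi,\Delta)$, and $F$ and $\varpi$ are summable,
then $|\sum_xF(x)|\le X^{o(1)}(\sum_x\varpi(x)+\Delta)$.
\item[(iii)] If $\nu$ is a divisor sum of level $D$ and $J\subset I$ is an
interval, then $\one_J\nu\in\cC(1,D)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Products of functions correspond to convolutions of measures, so
$F_1F_2\preceq F_1^+F_2^+$. Expanding the product gives (i). In (ii) the two
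measures have continuous densities $\widehat F$ and $\widehat{F^+}$, which we
compare at $0$. For (iii), the Fourier transform of $(1-|x|/2^j)_+$ is
nonnegative, and is $\gg2^j$ when $\|\theta\|\le2^{-j-1}$. Since
$|\widehat{\one_J}(\theta)|\le\min(X,\|\theta\|^{-1})$, we have
$\one_J\preceq C\sum_{2^j\le X}(1-|x|/2^j)_+$ for an absolute $C$. Multiply by
\eqref{eq:divmaj}, use the divisor bound for $x\ne0$, and put the value at
$x=0$ into $E$.
\end{proof}

\subsection{Bilinear sums}

Define the height of a frequency, and an associated norm, by
\[
 h(\theta):=\min\Bigl(X^{1/20},\ \min_{q\ge1}\bigl(q+X\|q\theta\|\bigr)\Bigr),
 \qquad
 \|\varpi\|_*:=\int_\T|\widehat\varpi(\theta)|\,h(\theta)^{-1/2}\,d\theta .
\]

\begin{lemma}[Bilinear estimate]\label{lem:bilinear}
Let $M,N\ge X^{1/20}$ with $MN=X^{1+o(1)}$, and let $|u_m|,|v_n|\le X^{o(1)}$.
Then
\begin{equation}\label{eq:vino}
 \Bigl|\sum_{m\le M}\sum_{n\le N}u_mv_ne(\theta mn)\Bigr|
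 \le X^{1+o(1)}h(\theta)^{-1/2}.
\end{equation}
If $F\in\cC(\varpi,\Delta)$ and $\varpi$ is summable, then
\begin{equation}\label{eq:typeII}
 \Bigl|\sum_{m\le M}\sum_{n\le N}u_mv_nF(mn)\Bigr|
 \le X^{1+o(1)}\bigl(\|\varpi\|_*+\Delta N^{-1/2}\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Put $h=h(\theta)$. Dirichlet's theorem gives a reduced fraction $a/q$ with
$q\le2X/h$ and $|q\theta-a|\le h/(2X)$. The definition of $h$ forces
$q\ge h/2$. The classical bound
$\sum_{|l|\le M}\min(N,\|l\theta\|^{-1})\ll(M/q+1)(N+q\log 2q)$ therefore gives
\begin{equation}\label{eq:L2}
 N\sum_{|n|\le2N}\Bigl|\sum_{m\le M}u_me(\theta mn)\Bigr|^2
 \le X^{2+o(1)}h^{-1}.
\end{equation}
This implies \eqref{eq:vino} by Cauchy--Schwarz.

Let $\mathsf t(n)=(1-|n|/2N)_+$, so that $\widehat{\mathsf t}\ge0$. The square
of the left side of \eqref{eq:typeII} is at most $X^{o(1)}N$ times
\begin{align*}
 \sum_n\mathsf t(n)\Bigl|\sum_mu_mF(mn)\Bigr|^2
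 &=\sum_{m,m'}u_m\overline{u_{m'}}\iint
 \widehat{\mathsf t}(m'\theta'-m\theta)\,d\fm(\theta)\,d\overline\fm(\theta')\\
 &\le X^{o(1)}\sum_n\mathsf t(n)\Bigl(\sum_mF^+(mn)\Bigr)^2 .
\end{align*}
We may now replace $F^+$ by $\varpi+E$. For $\varpi$ we use Fourier inversion,
Minkowski's inequality, and \eqref{eq:L2} with $u_m=1$. For $E$ we note that
$\sum_{|n|\le2N}\sum_mE(mn)\le(M+X^{o(1)})\Delta$, by the divisor bound for
$n\neq0$. The two contributions to \eqref{eq:typeII} are
$X^{1+o(1)}\|\varpi\|_*$ and $X^{o(1)}N^{1/2}M\Delta$.
\end{proof}

\subsection{Sieves and primes in short progressions}

We use three standard sieve results. In the last two, $P$ is a product of
distinct primes below $z$, and $V=\prod_{p\mid P}(1-1/p)$.

\emph{Selberg's sieve} \cite[Ch.~6]{IK}. For $\eps\le\theta\le1/2$ there is a
divisor sum $\nu_\theta\ge0$ of level $X^\theta$ with
\begin{equation}\label{eq:selberg}
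 \nu_\theta(p)\ge\log p\quad(p\in I\text{ prime}),\qquad
 \sum_{x\in I}\nu_\theta(x)\le\Bigl(\frac2\theta+o(1)\Bigr)|I| .
\end{equation}

\emph{The fundamental lemma} \cite[Ch.~6]{IK}. For large $s$ there are sums
$\nu^\pm(y)=\sum_{d\mid P,\,d\le z^s}\lambda_d^\pm\one_{d\mid y}$ with
$|\lambda_d^\pm|\le1$ and $\nu^-(y)\le\one_{(y,P)=1}\le\nu^+(y)$, both of mean
$(1+O(e^{-s}))V$.

\emph{The linear sieve} \cite{Iw}. Let $\cA(n)\ge0$ be finitely supported, let
$\cX>0$, and put $r(d)=\sum_{d\mid n}\cA(n)-\cX/d$. If $D=z^s$ with $s\ge1$,
then, as $D\to\infty$,
\[
 \cX V(\mathsf f(s)-o(1))-\sum_{\substack{d\mid P\\ d\le D}}|r(d)|
 \le\sum_{(n,P)=1}\cA(n)\le
 \cX V(\mathsf F(s)+o(1))+\sum_{\substack{d\mid P\\ d\le D}}|r(d)| .
\]
Here $\mathsf F$ and $\mathsf f$ are continuous, $s\mathsf F(s)=2e^\gamma$ for
$s\le3$, and $\mathsf f(s)=0$ for $s\le2$. Beyond these ranges
$(s\mathsf F(s))'=\mathsf f(s-1)$ and $(s\mathsf f(s))'=\mathsf F(s-1)$.

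We also need the following consequence of Gallagher's prime number theorem
\cite[Theorem~7]{Gal}; see also \cite[Lemma~4.3]{MV}.

\begin{lemma}[Primes in short progressions]\label{lem:gallagher}
There is an absolute $c_0>0$ with the following property. Let
$\exp(\sqrt{\log x})\le Q\le x^{c_0}$ and $q\le Q$, and let $J\subset[x/2,x]$
be an interval of length $|J|\ge x/Q$. Then
\begin{equation}\label{eq:gal1}
 \sum_{\chi\bmod q}\Bigl|\sum_{p\in J}\chi(p)\log p\Bigr|\ll|J| .
\end{equation}
If all prime factors of $q$ divide a fixed integer, and $x$ is large in terms
of that integer, then for $(a,q)=1$,
\begin{equation}\label{eq:gal2}
 \sum_{\substack{p\in J\\p\equiv a\ (q)}}\log p
 =\Bigl(1+O\bigl(e^{-c_0\log x/\log Q}\bigr)\Bigr)\frac{|J|}{\phi(q)} .
\end{equation}
\end{lemma}

A possible exceptional zero contributes $O(|J|)$ to \eqref{eq:gal1}. It does
not occur in \eqref{eq:gal2}, since the real characters to such moduli have
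bounded conductor.

\section{The Fourier transform of the reversal}\label{sec:one}

Fix a base $b$, and let $X$ be adapted to $b$, with exponent $k$. Put $Y=b^k$
and $W=b(b^2-1)$. Let $R$ be the involution of $[0,Y)\cap\Z$ that reverses
strings of $k$ digits, leading zeros included. Every $x\in I$ has $k$ digits
and leading digit $1$. Hence
\begin{equation}\label{eq:cong}
 R(x)=\rev_b(x),\qquad R(x)\equiv1\ (\mathrm{mod}\ b),\qquad
 R(x)\equiv b^{k-1}x\ (\mathrm{mod}\ b^2-1)\qquad(x\in I).
\end{equation}
If also $(x,W)=1$, then $(R(x),W)=1$ and $R(x)\ge b^{k-1}$. For a function $F$
on $\Z$, let $\cR F(x)=F(R(x))$ for $0\le x<Y$, and $\cR F(x)=0$ otherwise.

\subsection{A positive definite kernel}

Put
\[
 P_b(\theta):=\frac1b\sum_{a=0}^{b-1}e(a\theta),\qquad
 \psi(\theta):=\Bigl(1+\frac{b^2}{25}\sin^2\pi\theta\Bigr)^{-1/2}.
\]

\begin{lemma}[The one-digit majorant]\label{lem:psi}
We have $\psi(\theta)=\mathbb E\,e(v\theta)$ for an integer-valued random
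variable $v$ with exponentially decaying tails. Moreover,
$|P_b(\theta)|<\psi(\theta)$ for $\theta\notin\Z$, and
\begin{equation}\label{eq:lip}
 \psi(\theta+\eta)\le(1+b|\eta|)\psi(\theta).
\end{equation}
\end{lemma}

\begin{proof}
With $a=b^2/25$ we have
$\psi(\theta)=(1+a)^{-1/2}(1-\frac a{1+a}\cos^2\pi\theta)^{-1/2}$. This is a
power series in $\cos^2\pi\theta=(2+e(\theta)+e(-\theta))/4$ with positive,
geometrically decaying coefficients, and $\psi(0)=1$. This proves the first
claim. The function $1/\psi$ is at least $1$ and has Lipschitz constant at
most $\pi b/5$, which gives \eqref{eq:lip}.

Let $0<|\theta|\le1/2$ and $s=b|\sin\pi\theta|$. If $|\theta|\ge1/(2b)$, then
$s^2\ge2$, so $|P_b(\theta)|^2\le s^{-2}<\psi(\theta)^2$. If
$|\theta|\le1/(2b)$, then, for independent uniform digits $u,u'$,
\[
 1-|P_b(\theta)|^2=2\,\mathbb E\sin^2\pi(u-u')\theta
 \ge\tfrac43(b^2-1)\theta^2\ge s^2/\pi^2>s^2/25 .
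\]
Thus $|P_b(\theta)|^2<1-s^2/25\le\psi(\theta)^2$.
\end{proof}

Since $\psi(\theta)\ll\min(1,(b\|\theta\|)^{-1})$, there is an absolute
$C_0\ge2$ with
\[
 \sup_\theta\sum_{a=0}^{b-1}\psi\Bigl(\frac{\theta+a}b\Bigr)
 \le C_0\log b=:b^{\alpha}.
\]
The exponent $\alpha=\alpha_b$ tends to $0$ as $b\to\infty$. From now on every
base is so large that $\alpha\le1/100$. Iterating the row-sum bound gives
\begin{equation}\label{eq:L1}
 \int_\T\prod_{t<n}\psi(b^t\theta)\,d\theta\le b^{(\alpha-1)n}.
\end{equation}
For real $1\le Z\le Z'\le Y$ put
$\Phi_{Z,Z'}(\theta)=\prod_{Z\le b^t<Z'}\psi(b^t\theta)$, and let
$\Phi=\Phi_{1,Y}$. The passage from row sums to sampling and hybrid estimates
follows Maynard \cite{MayInv,MayIMRN}; see also \cite[Section~7]{HRY}.

\begin{lemma}[Sampling]\label{lem:sampling}
Let $J\subset\T$ be an arc of length $1/Z$, and let $\Xi\subset J$ be
$1/Z'$-separated. Then
\[
 Z'\int_J\Phi_{Z,Z'}(\theta)\,d\theta
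 +\sum_{\theta\in\Xi}\ \sup_{|\eta|\le1/Z'}\Phi_{Z,Z'}(\theta+\eta)
 \ll_b(Z'/Z)^\alpha .
\]
\end{lemma}

\begin{proof}
The function $\Phi_{Z,Z'}$ has a period of length at most $1/Z$, and its mean
is $\ll_b(Z'/Z)^{\alpha-1}$ by \eqref{eq:L1}. This bounds the integral. By
\eqref{eq:lip}, the function varies by a factor $O_b(1)$ on arcs of length
$2/Z'$, so the sum is bounded by $O_b(Z')$ times a similar integral.
\end{proof}

\subsection{Majorants for reversed functions}

Let $v_0,\dots,v_{k-1}$ be independent copies of $v$, and put
$\xi=\sum_tv_tb^t$ and $\xi^*=\sum_tv_tb^{k-1-t}$. Define a positive operator
and a density by
\[
 \cL F(x):=Y\,\mathbb E\bigl[\one_{\xi^*=x}F(\xi)\bigr],\qquad
 \rho(x):=\cL1(x)=Y\,\mathbb P(\xi=x).
\]
Then $\widehat\rho=Y\Phi$. By \eqref{eq:L1},
\begin{equation}\label{eq:rho}
 \sum_x\rho(x)=Y,\qquad 0\le\rho\le Y^\alpha,\qquad
 \sum_x\cL E(x)\le Y^\alpha\sum_xE(x)\quad(E\ge0).
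\end{equation}
We say that $\theta$ has a \emph{change} at $t$ if
$\|(b^2-1)b^t\theta\|\ge1/(2b)$. Let $\cN(\theta)$ count the changes with
$0\le t\le k-2$. Finally put
\[
 \Psi(\theta,\beta):=\prod_{t<k}\psi(b^t\theta-b^{k-1-t}\beta)
 =\Psi(\beta,\theta).
\]
The product formula and the elimination of $\beta$ in the next proof are
familiar from \cite{DMRSS,DRS}.

\begin{lemma}[Reversal of a majorant]\label{lem:reversal}
There is $c_b>0$ such that, if $F\preceq F^+$ with measures $\fm,\fm^+$, then
\begin{align}
 |\widehat{\cR F}(\beta)|&\le
 Y\int e^{-c_b\max(\cN(\theta),\cN(\beta))}\Psi(\theta,\beta)\,d|\fm|(\theta),
 \label{eq:gain}\\
 \widehat{\cL F^+}(\beta)&=Y\int\Psi(\theta,\beta)\,d\fm^+(\theta).
 \label{eq:Lhat}
\end{align}
In particular, $F\in\cC(\varpi,\Delta)$ implies
$\cR F\in\cC(\cL\varpi,X^\alpha\Delta)$.
\end{lemma}

\begin{proof}
The identity $\mathbb E\,e(\theta\xi-\beta\xi^*)=\Psi(\theta,\beta)$ gives
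\eqref{eq:Lhat}. With $\theta_t=b^t\theta-b^{k-1-t}\beta$ we have
\[
 \sum_{0\le u<Y}e(\theta u-\beta R(u))=Y\prod_{t<k}P_b(\theta_t),
 \qquad b\theta_{t+1}-\theta_t=(b^2-1)b^t\theta .
\]
Hence at least $\cN(\theta)/2$ indices satisfy $\|\theta_t\|\ge1/(2b(b+1))$.
By symmetry the same holds with $\cN(\beta)$. At these indices $|P_b|/\psi$ is
bounded away from $1$, by Lemma~\ref{lem:psi} and compactness. This proves
\eqref{eq:gain}. It follows that $\cR F\preceq\cL F^+$, and \eqref{eq:rho}
gives the last assertion.
\end{proof}

\subsection{Frequencies with few changes}

\begin{lemma}[Few frequencies have few changes]\label{lem:few}
\leavevmode
\begin{enumerate}
\item[(i)] For every $\sigma>0$ there is $\vartheta_0=\vartheta_0(b,\sigma)>0$
such that, for all $L\ge1$, the $\theta\in\T$ with at most $\vartheta_0L$
changes in $0\le t<L$ are covered by $b^{2+\sigma L}$ arcs of length $b^{-L}$.
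\item[(ii)] There is $\vartheta=\vartheta(b,\tau)>0$ such that the set $\cW$
of reduced fractions $a/d\in\T$ with $(d,b)=1$, $d\le X^{1/2}/b$, and
$\cN(a/d)\le\vartheta k$ satisfies, for large $X$,
\begin{equation}\label{eq:weak}
 \sum_{a/d\in\cW,\ d\nmid b^2-1}d^{-1/3}\le\tau .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\omega_t\in[-\frac12,\frac12)$ represent $(b^2-1)b^t\theta$. The integer
$a_t=b\omega_t-\omega_{t+1}$ has $|a_t|\le(b+1)/2$, and it vanishes unless
there is a change at $t$. The numbers $a_0,\dots,a_{L-1}$ confine $\omega_0$
to an arc of length $b^{-L}$. There are at most
$\sum_{j\le\vartheta_0L}\binom Lj(b+1)^j\le b^{\sigma L}$ possibilities when
$\vartheta_0$ is small. This proves (i).

For (ii), take $\sigma=1/12$ and $\vartheta\le\vartheta_0/4$. Given
$1\le D\le X^{1/2}/b$, let $L$ be minimal with $b^L>D^2$. The range
$0\le t\le k-2$ contains at least $k/(2L)$ disjoint blocks of length $L$. A
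fraction in $\cW$ has at most $\vartheta_0L$ changes in at least half of them.
Multiplication by $b$ permutes the fractions with $d\le D$ and $(d,b)=1$, and
an arc of length $b^{-L}$ contains at most one of these. By (i), at most
$2b^{2+\sigma L}\ll_bD^{1/6}$ elements of $\cW$ have $d\le D$. The terms with
$d>D_0$ in \eqref{eq:weak} therefore sum to at most $\tau$, for some
$D_0=D_0(b,\tau)$.

If $d\le D_0$ and $d\nmid b^2-1$, then the sequence $\omega_t$ is nonzero and
periodic, with period at most $d$. Its modulus grows by a factor $b$ whenever
there is no change, so every period contains a change. Such fractions do not
lie in $\cW$ if $\vartheta\le1/(2D_0)$ and $k$ is large.
\end{proof}

\begin{definition}[Sieve functions]
Let $A\ge1$. An $A$-sieve function for the base $b$ is a divisor sum $G\ge0$
of level at most $X^{1/2}/b$, involving only moduli coprime to $W$, such that
$|\widetilde G(q)|\le Aq^{-1/3}$ for all $q\ge1$.
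\end{definition}

\begin{lemma}[Decomposition of a sieve function]\label{lem:decomp}
There is $c=c(b,\tau)>0$ such that every $A$-sieve function of level $D$ can
be written as $G=\overline G+G^\flat+G^\sharp$, where $|G^\flat|\le A\tau$ and
$\cR G^\sharp\in\cC(X^{-c}\rho,X^\alpha D)$. Also
$\cR G\in\cC(X^\alpha,X^\alpha D)$.
\end{lemma}

\begin{proof}
Let $G^\flat$ collect the nonzero frequencies of $G$ in $\cW$, and let
$G^\sharp$ collect those outside $\cW$. The bound for $G^\flat$ follows from
\eqref{eq:weak}. By \eqref{eq:divmaj} and Lemma~\ref{lem:reversal},
\[
 \cR G^\sharp\preceq X^{-c+o(1)}\cL\mathsf d_D,\qquad
 \cR G\preceq X^{o(1)}\cL\mathsf d_D .
\]
The divisor bound gives $\cL\mathsf d_D\le X^{o(1)}\rho+E$, where
\[
 \sum_xE(x)\le DY\,\mathbb P\bigl(\xi=0\text{ or }|\xi|>X^2\bigr)
 \ll_bDX^\alpha
\]
by \eqref{eq:rho} and the exponential tails of $v$. For $\cR G$ we also use
$\rho\le Y^\alpha$.
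\end{proof}

\subsection{Hybrid estimates}

When several bases occur, subscripts indicate the base.

\begin{proposition}[Hybrid estimates in one and two bases]\label{prop:hybrid}
We have $\|\rho_b\|_*\ll_b1$. Moreover, let $\eta>0$, let $B$ be sufficiently
large in terms of $b$ and $\eta$, and let $X$ be adapted to both $b$ and $B$.
Then $\|\cL_B\rho_b\|_*\le X^{\eta+o(1)}$.
\end{proposition}

\begin{proof}
Let $\mathfrak M(H)$ be the union of the arcs $|\theta-a/q|\le H/X$ with
$q\le H$. By the definition of the height,
\begin{equation}\label{eq:dyadic}
 \|\varpi\|_*\ll X^{-1/40}\int_\T|\widehat\varpi|
 +\sum_{H=2^j\le2X^{1/20}}H^{-1/2}\int_{\mathfrak M(H)}|\widehat\varpi| .
\end{equation}
We have $\widehat\rho\le Y\Phi_{1,H^2}\Phi_{X/H,X}$, and the fractions $a/q$
are $H^{-2}$-separated. Lemma~\ref{lem:sampling}, applied to the suprema of
the first factor and the integrals of the second, gives
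$\int_{\mathfrak M(H)}\widehat\rho\ll_bH^{3\alpha}$. Since
$\int\widehat\rho\le Y^\alpha$, the first assertion follows. The second is
proved in Appendix~\ref{app:hybrid}.
\end{proof}

\section{Reversals in several bases}\label{sec:several}

\subsection{Products of three primes in one base}

The switching step of Chen's sieve involves the following weights. Let $U^3$
be a fixed multiple of $X$ with $U^3\ge Y$. For $X^{1/10}\le M\le U$ put
$N=2U^3/M$. Let $f_M(y)$ count the representations $y=p_1p_2p_3$ with
$p_2p_3\le N$ and
\begin{equation}\label{eq:ranges}
 M\le p_1<2M,\qquad U\le p_2\le(U^3/M)^{1/2}.
\end{equation}
The condition $p_2p_3\le N$ is automatic for $y\le Y$. Lemma~\ref{lem:bilinear}
applies to $f_M$, with $m=p_1$ and $n=p_2p_3$. Summing over
\eqref{eq:ranges}, we put
\[
 \mathfrak d_M:=\sum_{p_1,p_2}\frac1{p_1p_2\log(X/p_1p_2)} .
\]

\begin{lemma}[Reversed products of three primes]\label{lem:three}
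The following holds for all $c>0$ that are sufficiently small in terms of $b$
and $\tau$. Let $0\le\Gamma\le X^{o(1)}$ be supported on the $x\in I$ coprime
to $W$. Suppose that $\Gamma\in\cC(X^{c/2},\Delta)$, where
$X^\alpha\Delta\le N^{1/2}X^{-\eps}$. Then, up to a negligible error,
\[
 \sum_{x\in I}f_M(R(x))\Gamma(x)
 =(1+O(\tau))\frac W{\phi(W)}\,\mathfrak d_M\sum_x\Gamma(x).
\]
\end{lemma}

\begin{proof}
Write $f=f_M$, and take $\vartheta$ and $\cW$ from Lemma~\ref{lem:few}. Let
$\omega>0$ be small in terms of $b$ and $\tau$, and put
\[
 H=X^\omega,\qquad L=\lceil\log_2H\rceil,\qquad Q=b^{L+2}H^2,\qquad
 X_1=\lfloor X/H^2\rfloor .
\]
We may assume that $Q\le X^{1/100}$ and $3L+3\le\vartheta k/2$. Let
$\mathcal Z\subset\T$ consist of the points $a/d+j/b^L$ with $a/d\in\cW$,
$d\le H$, and $j\in\Z$. Define
\[
 f_0(y)=\frac1{X_1}\sum_{\zeta\in\mathcal Z}\sum_{0\le u<X_1}e(u\zeta)f(y-u),
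 \qquad
 \mathcal K(\theta)=\frac1{X_1}\sum_{\zeta\in\mathcal Z}\sum_{0\le u<X_1}
 e(u(\zeta-\theta)),
\]
so that $\widehat{f_0}=\mathcal K\widehat f$. The set $\mathcal Z$ is
$1/Q$-separated. Hence all of its points except one nearest to $\theta$
together contribute $O(Q^2/X_1)$ to $\mathcal K(\theta)$. It follows that
$|\mathcal K|\le2$, and that $\mathcal K(\theta)=1+O(1/H)$ within distance
$H/X$ of $\mathcal Z$.

\medskip\noindent\textbf{Step 1: Replacing $f$ by $f_0$.}
By Parseval,
\begin{equation}\label{eq:pars}
 \sum_y(f-f_0)(y)\,\cR\Gamma(y)
 =\int_\T(1-\mathcal K)\,\widehat f\ \overline{\widehat{\cR\Gamma}} .
\end{equation}
By Lemma~\ref{lem:few}(i), there is a fixed $0<\vartheta'\le\vartheta/2$ for
which $\mathfrak B=\{\theta:\cN(\theta)\le\vartheta'k\}$ has measure at most
$X^{-1+\omega/4}$.

Suppose that $\theta\in\mathfrak B$ and $h(\theta)\le H$. Every integer up to
$H$ composed of primes dividing $b$ divides $b^L$. Hence
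$\theta=a/d+j/b^L+\eta$ with $d\le H$, $(d,ab)=1$, and $|\eta|\le H/X$. If
$a/d$ has a change at $t$, then $\|(b^2-1)b^ta/d\|\ge1/(2b)+1/(2bd)$, because
$(d,b)=1$. For $L\le t\le k-2L-5$ we have $|(b^2-1)b^t\eta|\le1/(2bH)$, so
$\theta$ also has a change at $t$. Thus
$\cN(a/d)\le\cN(\theta)+3L+3\le\vartheta k$. Therefore $a/d\in\cW$ and
$1-\mathcal K(\theta)\ll1/H$. Using \eqref{eq:vino} when $h(\theta)>H$, we
obtain $|(1-\mathcal K)\widehat f|\le X^{1+o(1)}H^{-1/2}$ on all of
$\mathfrak B$. So $\mathfrak B$ contributes at most $X^{1-\omega/4+o(1)}$ to
\eqref{eq:pars}.

The rest of the integral is $\sum_yf(y)\overline{F(y)}$, where $F$ is the
inverse Fourier transform of
$\one_{\T\setminus\mathfrak B}(1-\overline{\mathcal K})\widehat{\cR\Gamma}$.
Take $c$ so small that $e^{-c_b\vartheta'k}\le X^{-c}$.
Lemma~\ref{lem:reversal} gives $F\preceq3X^{-c}\cL\Gamma^+$, so
$F\in\cC(X^{-c/2}\rho,X^\alpha\Delta)$. This contribution is negligible by
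\eqref{eq:typeII} and Proposition~\ref{prop:hybrid}.

\medskip\noindent\textbf{Step 2: Evaluation of $f_0$.}
On the support of $\cR\Gamma$ we have $b^{k-1}\le y<Y$ and $(y,W)=1$. Summing
over $j$ gives
\[
 f_0(y)=\sum_{a/d\in\cW,\ d\le H}\ \frac{b^L}{X_1}
 \sum_{0\le u<X_1,\ b^L\mid u}e(au/d)f(y-u).
\]
Fix $p_1,p_2$, and put $r=p_1p_2\le X^{2/3+o(1)}$. Then $p_3$ runs over
$J=((y-X_1)/r,y/r]$, where $\log p_3=(1+O(H^{-2}))\log(y/r)$. The number $r$
is coprime to all moduli below. If $\omega$ is small enough,
Lemma~\ref{lem:gallagher} applies to $J$ with $x=y/r$ and our $Q$, and the
relative error in \eqref{eq:gal2} is $O(\tau)$.

All fractions with $d\mid b^2-1$ lie in $\cW$. Together they give $q/X_1$
times the number of $p_3\in J$ with $rp_3\equiv y\pmod q$, where
$q=b^L(b^2-1)$. By \eqref{eq:gal2} this is
\[
 (1+O(\tau))\frac W{\phi(W)}\cdot\frac1{r\log(X/r)} .
\]
For any other $a/d$, expand $\one_{rp_3\equiv y\,(b^L)}e(-arp_3/d)$ in
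characters modulo $b^Ld$. Gauss sums modulo $d$ are at most $\sqrt d$ in
modulus, so each coefficient is at most $\sqrt d/\phi(b^Ld)$. By
\eqref{eq:gal1}, the fraction contributes
\[
 \ll\Bigl(\frac{\sqrt d}{\phi(d)}+H^{-2}\Bigr)\frac{b}{\phi(b)\,r\log(X/r)}
 \ll d^{-1/3}\frac W{\phi(W)}\cdot\frac1{r\log(X/r)} .
\]
Summing with \eqref{eq:weak}, and then over $p_1,p_2$, we obtain
$f_0(y)=(1+O(\tau))\mathfrak d_MW/\phi(W)$.
\end{proof}

\subsection{Independence of the reversals}

Fix $c(b,\tau)>0$ so that Lemmas~\ref{lem:decomp} and~\ref{lem:three} both
hold. For bases $b_1,\dots,b_K$, a subscript $j$ refers to $b_j$, and
$c_j=c(b_j,\tau)$. We call the bases \emph{well separated} if
$\alpha_j\le\eps/K$ for all $j$, and
\begin{equation}\label{eq:sep}
 \alpha_l\le\frac{c_j}{2K},\qquad
 \|\cL_l\rho_j\|_*\le X^{c_j/4+o(1)}\qquad(1\le j<l\le K).
\end{equation}
By Proposition~\ref{prop:hybrid}, this holds if each base is sufficiently
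large in terms of $\eps,K,\tau$ and the preceding base. From now on $X$ is
adapted to all the bases, and $U=(b_KX)^{1/3}$.

\begin{proposition}[Independence]\label{prop:indep}
Let $b_1,\dots,b_K$ be well separated. Let $G_j$ be an $A$-sieve function of
level $D_j$ for $b_j$, and let $\nu\ge0$ be a divisor sum of level $D_0$. The
following hold up to negligible errors.
\begin{enumerate}
\item[(i)] If $D_0D_1\cdots D_K\le X^{1-2\eps}$, then
\[
 \sum_{x\in I}\nu(x)\prod_jG_j(R_jx)
 =\Bigl(\prod_j\overline G_j+O_{A,K}(\tau)\Bigr)\sum_{x\in I}\nu(x).
\]
\item[(ii)] If $D_1\cdots D_K\le X^\eps$, then
\[
 \sum_{p\in I}\log p\prod_jG_j(R_jp)
 =\Bigl(\prod_j\overline G_j+O_{A,K}(\tau)\Bigr)|I| .
\]
\item[(iii)] Fix $i$. If $\nu$ vanishes unless $(x,W_i)=1$, and
$D_0\prod_{1\le j\le K,\,j\ne i}D_j\le(X/M)^{1/2}X^{-2\eps}$, then
\[
 \sum_{x\in I}f_M(R_ix)\nu(x)\prod_{j\ne i}G_j(R_jx)
 =\Bigl(\prod_{j\ne i}\overline G_j+O_{A,K}(\tau)\Bigr)
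 \frac{W_i}{\phi(W_i)}\,\mathfrak d_M\sum_{x\in I}\nu(x).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
We remove the factors in increasing order of the base. For a weight $u\ge0$
put $\Sigma_j=\sum_{x\in I}u(x)\prod_{l\ge j}G_l(R_lx)$.
Lemma~\ref{lem:decomp} and positivity give
\begin{equation}\label{eq:tele}
 \Sigma_j=\bigl(\overline G_j+O(A\tau)\bigr)\Sigma_{j+1}
 +\sum_{x\in I}u(x)F_j(x),\qquad
 F_j:=\cR_jG_j^\sharp\prod_{l>j}\cR_lG_l .
\end{equation}
By Lemmas~\ref{lem:basic}(i) and~\ref{lem:decomp}, and by \eqref{eq:sep},
\[
 F_j\in\cC(X^{-c_j/2}\rho_j,\Delta_j),\qquad
 \Delta_j:=\prod_{l\ge j}X^{\alpha_l}D_l .
\]
Consequently, for every divisor sum $\nu'$ of level $D'$ and every interval
$J\subset I$, Lemma~\ref{lem:basic} gives
\begin{equation}\label{eq:typeI}
 \Bigl|\sum_{x\in J}\nu'(x)F_j(x)\Bigr|
 \le X^{o(1)}\bigl(X^{1-c_j/2}+D'\Delta_j\bigr).
\end{equation}

For (i), take $u=\nu$. Since $D_0\Delta_j\le X^{1-\eps}$, the last sum in
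\eqref{eq:tele} is negligible by \eqref{eq:typeI}. Iterating proves (i).

For (ii), prime powers are negligible, so we may take $u=\Lambda$. Here
$\Delta_j\le X^{2\eps}$. Apply Vaughan's identity \cite[Ch.~13]{IK} with both
parameters equal to $X^{1/3}$. After partial summation, the linear terms are
of the form \eqref{eq:typeI} with $D'\le X^{2/3}$. The other terms are
$O(\log X)$ sums of the form \eqref{eq:typeII}, with $F=\one_IF_j$ and
$M,N\ge X^{1/3}$. All are negligible, since $\|\rho_j\|_*\le X^{o(1)}$.
Iteration and the prime number theorem prove (ii).

For (iii), take $u(x)=f_M(R_ix)\nu(x)$, and omit the index $i$ from the
products defining $\Sigma_j$, $F_j$, and $\Delta_j$. For $j<i$ the last sum in
\eqref{eq:tele} is $\sum_yf_M(y)\cR_i(\one_I\nu F_j)(y)$.
Lemma~\ref{lem:reversal} gives
\[
 \cR_i(\one_I\nu F_j)\in
 \cC\bigl(X^{-c_j/2}\cL_i\rho_j,\ X^{\alpha_i}D_0\Delta_j\bigr),
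 \qquad X^{\alpha_i}D_0\Delta_j\le N^{1/2}X^{-\eps}.
\]
So this sum is negligible by \eqref{eq:typeII} and \eqref{eq:sep}. It remains
to evaluate $\Sigma_i$. The function
$\Gamma=\one_I\nu\prod_{l>i}\cR_lG_l$ lies in $\cC(X^{c_i/2},D_0\Delta_i)$,
and $0\le\Gamma\le X^{o(1)}$ by the divisor bound. We apply
Lemma~\ref{lem:three} in the base $b_i$, and then evaluate $\sum_x\Gamma(x)$
by (i).
\end{proof}

\section{Level of distribution on average over the bases}\label{sec:level}

We choose the parameters in the following order. First $\eps$ is a small
absolute constant. Then $\kappa>0$ is small, $K$ is large, and $\tau$ is
small, each in terms of the preceding parameters. Finally $b_1,\dots,b_K$ are
any well separated bases. Put
\[
 \eta=(\log K)^{-1/2},\qquad T=K(\log K)^{3/2},\qquad
 \delta=\frac\eps{4T},\qquad
 \ell_j=\delta\,\frac{\phi(W_j)}{W_j}\log X .
\]
Let $\one_j(y)$ indicate that $y$ has no prime factor $p<X^\kappa$ with
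$p\nmid W_j$. By Mertens' theorem its mean is
\begin{equation}\label{eq:V}
 V_j=(1+o(1))\frac{W_j}{\phi(W_j)}\cdot\frac{e^{-\gamma}}{\kappa\log X}.
\end{equation}

\subsection{The weights}

We write the Maynard--Tao weights \cite{MayGaps} in the orthogonal basis of
Ramanujan sums. For squarefree $r$ let $s_r=\prod_{p\mid r}s_p$, where
$s_p(y)=(1-p\one_{p\mid y})/(p-1)$. For $1\le j,t\le K$ put
\[
 g_{j,t}=L_{j,t}^{-1/2}\sum_rs_r,\qquad
 L_{j,t}=\sum_r\frac1{\phi(r)}=(1+o(1))\ell_j ,
\]
where $r$ runs over the squarefree integers in $[X^{(t-1)\delta},X^{t\delta})$
coprime to $W_j$. Then $g_{j,t}$ is a divisor sum of level $X^{t\delta}$. The
functions $s_p$ and $s_p^2$ have means $0$ and $1/(p-1)$, so
$g_{j,1},\dots,g_{j,K}$ are orthonormal. Since $K\delta\le\kappa$, we have
$g_{j,t}(y)=L_{j,t}^{1/2}$ whenever $\one_j(y)=1$.

Let $a_t=a/t$ for $1\le t\le K$, with $a>0$ chosen so that $\sum_ta_t^2=1$.
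Put $\sigma=\sum_ta_t\asymp\log K$, and define
\[
 w(x):=\Biggl(\ \sum_{\substack{1\le t_1,\dots,t_K\le K\\t_1+\dots+t_K\le T}}
 \ \prod_{j=1}^Ka_{t_j}g_{j,t_j}(R_jx)\Biggr)^2\qquad(x\in I).
\]
The divisor bound gives $w\le X^{o(1)}$. For $\cJ\subset\{1,\dots,K\}$, define
$w_\cJ\ge0$ by replacing $g_{i,t}(R_ix)$ with $L_{i,t}^{1/2}$ for every
$i\in\cJ$. Thus $w(x)=w_\cJ(x)$ if $\one_i(R_ix)=1$ for all $i\in\cJ$.

\begin{lemma}[Structure of the weights]\label{lem:weights}
Let $|\cJ|\le2$. Then $w_\cJ/\prod_{i\in\cJ}\sigma^2\ell_i$ is a linear
combination, with coefficients $O_K(1)$, of $O_K(1)$ products
$\prod_{j\notin\cJ}G_j(R_jx)$. In each product the $G_j$ are $O(1)$-sieve
functions whose levels have product at most $X^\eps$. Replacing every $G_j$ by
its mean turns this linear combination into $1+O(\eta)$.
\end{lemma}

\begin{proof}
Expand the square, and write
$4g_{j,t}g_{j,t'}=(g_{j,t}+g_{j,t'})^2-(g_{j,t}-g_{j,t'})^2$. Each square has
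level at most $X^{2\delta(t+t')}$, so the product of the levels is at most
$X^{4\delta T}=X^\eps$.

The Fourier coefficients of $s_p$ and $s_p^2$ at nonzero frequencies are at
most $1/(p-1)$ in modulus. Hence the coefficient of $s_rs_{r'}$ at a reduced
fraction with denominator $q$ vanishes unless $q$ is squarefree, $r=dm$, and
$r'=d'm$, with $d,d'\mid q$ and $(m,q)=1$. In that case it is at most
$1/(\phi(q)\phi(m))$. For fixed $d,d'$, the sum of $1/\phi(m)$ is at most
$2\ell_j$. The coefficient of $g_{j,t}g_{j,t'}$ is therefore
$\ll\prod_{p\mid q}4/(p-1)\ll q^{-1/3}$, as required.

By orthonormality, replacing the $G_j$ by their means turns $w_\cJ$ into
\[
 \sum_{(t_j)_{j\notin\cJ}}\ \prod_{j\notin\cJ}a_{t_j}^2
 \Biggl(\ \sum_{\substack{(t_i)_{i\in\cJ}\\t_1+\dots+t_K\le T}}
 \ \prod_{i\in\cJ}a_{t_i}L_{i,t_i}^{1/2}\Biggr)^2 .
\]
The square is at most $(1+o(1))\prod_{i\in\cJ}\sigma^2\ell_i$, with equality
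if $\sum_{j\notin\cJ}t_j\le T-2K$. Regard the $t_j$ as independent variables
with law $a_t^2$. Each has mean $O(\log K)$, so by Markov's inequality the
last condition fails with probability $O(\eta)$.
\end{proof}

Since $\tau$ is small, Proposition~\ref{prop:indep}(ii) now gives
\begin{equation}\label{eq:mass}
 \sum_{p\in I}w(p)\log p=(1+O(\eta))|I| .
\end{equation}

\subsection{Integers without small prime factors}

Put $D=X^{1/2-3\eps}$, and let $\cD$ be the set of $d\le D$ with no prime
factor below $X^\kappa$. Note that $\sum_{d\in\cD}1/d\ll1/\kappa$.

\begin{lemma}[Approximation by sieve functions]\label{lem:rough}
For each $j$ there are functions $\mathsf U_j,\mathsf E_j$ with
$0\le\mathsf U_j-\one_j\le\mathsf E_j$ and the following property. If
$\mathsf H(y)=\sum_{d\in\cD'}\one_{d\mid y}$ with $\cD'\subset\cD$, then
$V_j^{-1}\mathsf U_j\mathsf H$ and $V_j^{-1}\mathsf E_j\mathsf H$ are
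$O(1/\kappa)$-sieve functions for $b_j$ of level $X^\eps D$. Their means are
$(1+O(e^{-\eps/2\kappa}))\overline{\mathsf H}$ and
$O(e^{-\eps/2\kappa})\overline{\mathsf H}$, respectively.
\end{lemma}

\begin{proof}
Split the primes $p<X^\kappa$ with $p\nmid W_j$ at $\exp(\sqrt{\log X})$. Let
$\nu_1^\pm$ and $\nu_2^\pm$ be the sums of level $X^{\eps/2}$ given by the
fundamental lemma for the smaller and the larger primes. Put
\[
 \mathsf U_j=\nu_1^+\nu_2^+,\qquad
 \mathsf E_j=(\nu_1^+-\nu_1^-)\nu_2^++\nu_1^+(\nu_2^+-\nu_2^-).
\]
The inequalities are immediate. The two sieves and $\mathsf H$ involve
disjoint sets of primes, so means and Fourier coefficients factor. This gives
the stated means.

It remains to bound the Fourier coefficients of the two normalized functions.
For $q>(\log X)^4$ the trivial bound $O((\log X)^2/q)$ suffices. For smaller
$q$, the coefficient is obtained from $\widetilde{\nu_1^\pm}(q)$ and the means
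of the other factors. Let $V'$ be the density of the integers that survive the
first sieve. Their indicator has Fourier coefficients at most $V'/\phi(q)$ in
modulus. It differs from $\nu_1^\pm$ by a function of constant sign and of
mean $O(V'e^{-\eps\sqrt{\log X}/2})$. Hence
$\widetilde{\nu_1^\pm}(q)\ll V'q^{-1/3}$, which completes the proof.
\end{proof}

\subsection{The second moment}

By \eqref{eq:V}, for every $j$,
\begin{equation}\label{eq:p}
 \sigma^2\ell_jV_j=(1+o(1))\fp,\qquad
 \fp:=\frac{e^{-\gamma}\delta\sigma^2}\kappa,\qquad
 K\fp\asymp\frac\eps\kappa(\log K)^{1/2}.
\end{equation}
The essential point is that $K\fp\to\infty$ with $K$. The sequence to be
sifted, and its expected mass, are
\[
 \cA(n):=\sum_{j=1}^K\one_j(n)\sum_{p\in I,\ R_jp=n}w(p)\log p,\qquad
 \cX:=K\fp|I| .
\]

\begin{proposition}[Weighted level of distribution $1/2$]\label{prop:level}
For all large $X$,
\[
 \sum_{d\in\cD}\Bigl|\sum_{d\mid n}\cA(n)-\frac\cX d\Bigr|\le\eps\kappa\cX .
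\]
\end{proposition}

\begin{proof}
For suitable signs in $\mathsf H(y)=\sum_{d\in\cD}\pm\one_{d\mid y}$, the left
side equals
\begin{equation}\label{eq:dual}
 \sum_{p\in I}w(p)Z(p)\log p-\cX\overline{\mathsf H},\qquad
 Z=\sum_{j=1}^KZ_j,\qquad Z_j(x)=\one_j(R_jx)\mathsf H(R_jx).
\end{equation}
Let $\nu=\nu_\eps$ be as in \eqref{eq:selberg}, and put
$\eta_1=\kappa^{-2}(e^{-\eps/2\kappa}+\eta)$. We claim that, for $|\cJ|\le2$,
\begin{equation}\label{eq:moments}
 \sum_{x\in I}\nu(x)w(x)\prod_{i\in\cJ}Z_i(x)
 =\fp^{|\cJ|}\Bigl(\overline{\mathsf H}^{\,|\cJ|}+O(\eta_1)\Bigr)
 \sum_{x\in I}\nu(x).
\end{equation}

First replace $w$ by $w_\cJ$, which does not change the sum. Splitting each
copy of $\mathsf H$ according to the signs, it suffices to treat sums as in
Lemma~\ref{lem:rough}. Next replace $\one_i$ by $\mathsf U_i$. If
$\cJ=\{i,j\}$, the error is bounded by the sum in which
$\mathsf U_i\mathsf U_j$ is replaced by
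$\mathsf E_i\mathsf U_j+\mathsf U_i\mathsf E_j$; if $\cJ=\{i\}$ we use
$\mathsf E_i$. Now expand $w_\cJ$ by Lemma~\ref{lem:weights}. In each term the
product of the levels is at most
\[
 X^\eps\cdot X^\eps\cdot(X^\eps D)^2=X^{1-2\eps},
\]
so Proposition~\ref{prop:indep}(i) applies. The means are given by
Lemmas~\ref{lem:weights} and~\ref{lem:rough}, and the normalizing factors by
\eqref{eq:p}. The errors $O_{\kappa,K}(\tau)$ are at most $\eta$ by the choice
of $\tau$. This proves \eqref{eq:moments}.

An integer in $[1,X^2]$ has at most $4^{1/\kappa}$ divisors in $\cD$, so
$Z_j(x)^2\le16^{1/\kappa}\one_j(R_jx)$. The proof of \eqref{eq:moments} also
applies to $\mathsf H=1$, and this bounds the diagonal terms. Therefore
\[
 \sum_{x\in I}\nu(x)w(x)\bigl(Z(x)-K\fp\overline{\mathsf H}\bigr)^2
 \ll\bigl(\eta_1(K\fp)^2+16^{1/\kappa}K\fp\bigr)\frac{|I|}\eps .
\]
By Cauchy--Schwarz, \eqref{eq:selberg}, and \eqref{eq:mass}, the quantity
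\eqref{eq:dual} is
\[
 \ll\Biggl(\eps^{-1/2}\Bigl(\eta_1+\frac{16^{1/\kappa}}{K\fp}\Bigr)^{1/2}
 +\frac\eta\kappa\Biggr)\cX .
\]
As $K\to\infty$, the bracket tends to
$\eps^{-1/2}\kappa^{-1}e^{-\eps/4\kappa}$. We obtain the proposition by taking
$\kappa$ small and then $K$ large.
\end{proof}

\section{From the level of distribution to almost primes}\label{sec:chen}

We now apply Chen's weights and switching argument \cite{Chen}. The switched
sum has a lower level than in the classical case, so the constant has to be
recomputed.

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Fix $\eps,\kappa,K,\tau$ as in Section~\ref{sec:level}, and choose
$\mathcal B$ so that the bases are increasing and well separated. Put
\[
 z=(2X)^{1/10},\qquad \cU=\kappa e^\gamma\cX=K\delta\sigma^2|I| .
\]
By \eqref{eq:cong}, $\cA$ is supported on integers $1<n<U^3$ with no prime
factor below $X^\kappa$. Let $M$ run over the numbers $2^jz<U$ with $j\ge0$.
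Write $\Omega(n)$ for the number of prime factors of $n$. If $n<U^3$ is
squarefree and has no prime factor below $z$, then
\begin{equation}\label{eq:chen}
 \one_{\Omega(n)\le2}\ge1-\frac12\sum_{z\le p<U}\one_{p\mid n}
 -\frac12\sum_Mf_M(n).
\end{equation}
Indeed, if $\Omega(n)\ge3$, then $n$ has a prime factor below $U$. If it has
only one, then $n=p_1p_2p_3$ with $p_1<U\le p_2<p_3$, and some $f_M$ counts
$n$.

The integers divisible by the square of a prime $p\ge z$ have negligible
weight. Sum \eqref{eq:chen} against $\cA(n)$ over the $n$ with no prime factor
below $z$, and write the right side as $S_1-\frac12S_2-\frac12S_3$.

We apply the linear sieve with the primes in $[X^\kappa,z)$, for which
$\cX V=(10e^{-\gamma}+o(1))\cU$. We use level $D$ for $S_1$, and level $D/p$
for the multiples of $p$ in $S_2$. In either case each modulus in $\cD$ occurs
at most once. By Proposition~\ref{prop:level}, the remainders total at most
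$\eps\cU$. Since $\log D/\log z=5-30\eps+o(1)$, we obtain
\begin{align*}
 S_1&\ge\bigl(10e^{-\gamma}\mathsf f(5)-O(\eps)\bigr)\cU,\\
 S_2&\le\Bigl(10e^{-\gamma}\int_{1/10}^{1/3}\mathsf F(5-10u)\frac{du}u
 +O(\eps)\Bigr)\cU .
\end{align*}

For $S_3$, fix a base $b_i$ and write $M=X^u$. Put $\theta=(1-u)/2-4\eps$ and
$\nu(x)=\nu_\theta(x)\one_{(x,W_i)=1}$, which has level $W_iX^\theta$. The
corresponding part of $S_3$ is at most
\[
 \sum_{x\in I}f_M(R_ix)\nu(x)w_{\{i\}}(x)
 \le(1+O(\eps))\,\sigma^2\ell_i\frac{W_i}{\phi(W_i)}\,\mathfrak d_M\,
 \frac{4|I|}{1-u}
 =(1+O(\eps))\frac{4\,\mathfrak d_M\log X}{1-u}\cdot\frac\cU K ,
\]
up to a negligible error. Here we used Lemma~\ref{lem:weights},
Proposition~\ref{prop:indep}(iii), and \eqref{eq:selberg}. For each $p_1$, the
sum over $p_2$ in $\mathfrak d_M\log X$ equals $1/p_1$ times
\[
 \int_{1/3}^{(1-u)/2}\frac{dv}{v(1-u-v)}+o(1)=\frac{\log(2-3u)}{1-u}+o(1).
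\]
Summing over $p_1$, $M$, and $i$ gives
\[
 S_3\le\Bigl(4\int_{1/10}^{1/3}\frac{\log(2-3u)}{u(1-u)^2}\,du
 +O(\eps)\Bigr)\cU .
\]

Thus $S_1-\frac12S_2-\frac12S_3\ge(\mathfrak C-O(\eps))\cU$, where
\begin{equation}\label{eq:C}
 \mathfrak C:=10e^{-\gamma}\mathsf f(5)
 -5e^{-\gamma}\int_{1/10}^{1/3}\mathsf F(5-10u)\frac{du}u
 -2\int_{1/10}^{1/3}\frac{\log(2-3u)}{u(1-u)^2}\,du .
\end{equation}
Appendix~\ref{app:constant} shows that $\mathfrak C>0.019$. For small $\eps$,
the integers with at most two prime factors, all at least $z$, therefore have
$\cA$-weight at least $\cU/100=X^{1-o(1)}$. Each pair $(j,p)$ has weight at
most $X^{o(1)}$, and $z>p^{1/10}$. Hence
$\sum_j\pi^*_{b_j}(2X)\ge X^{1-o(1)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that the conclusion fails for infinitely many bases. We can then
choose $b_1,\dots,b_K$ among them that satisfy the growth condition of
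Theorem~\ref{thm:finite}. There is $c>0$ such that $\pi^*_{b_j}(x)\le x^{1-c}$
for all $j$ and all large $x$. By Dirichlet's theorem on simultaneous
approximation, there are arbitrarily large $t$ lying within $1/10$ of an
integer multiple of each $\log b_j$. Then $X=e^{t+1/10}$ is adapted to every
$b_j$, because $e^{1/5}<4/3$. This contradicts Theorem~\ref{thm:finite}.
\end{proof}

\appendix

\section{The hybrid estimate for two bases}\label{app:hybrid}

\begin{proof}[Proof of the second assertion of Proposition~\ref{prop:hybrid}]
Unprimed symbols refer to $b$ and primed symbols to $B$. Write $Y'=B^n$ and
$\varpi=\cL_B\rho_b$. Then $\widehat\varpi\ge0$ and
$\int\widehat\varpi=\varpi(0)\le X^{\alpha+\alpha'+o(1)}$. We shall prove
\begin{equation}\label{eq:goal}
 \int_{\mathfrak M(H)}\widehat\varpi\le C_b^{\,n}X^{\alpha'+o(1)}H^{5\alpha}
 \qquad(1\le H\le2X^{1/20}),
\end{equation}
where $C_b$ depends only on $b$. Since $C_b^n=X^{\log C_b/\log B+o(1)}$ and
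$\alpha'\to0$ as $B\to\infty$, the assertion then follows from
\eqref{eq:dyadic}.

\medskip\noindent\textbf{Step 1: Reversing the frequencies.}
Write each $q\le H$ as $q_0d$, where $(d,B)=1$ and all prime factors of $q_0$
divide $B$. There are $X^{o(1)}$ values of $q_0$, so we fix one. The
corresponding arcs lie within $1/Y'$ of the finite set
\[
 \Theta:=\Bigl\{\frac a{q_0d}+\frac s{Y'}:\ a,s\in\Z,\ |s|\le BH,\
 d\le H,\ (d,B)=1\Bigr\}\subset\T .
\]
If $\theta=0.d_0d_1\ldots$ in base $B$, put $\theta^*=0.d_{n-1}\ldots d_0$.
For $t<n$, the fractional parts of $B^t\theta$ and $B^{n-1-t}\theta^*$ both
lie in $[d_t/B,(d_t+1)/B)$. By \eqref{eq:lip},
\[
 \Psi'(\theta_1,\beta)\le3^n\Phi'(\beta-\theta^*)
 \qquad\text{whenever }\|\theta_1-\theta\|\le1/Y' .
\]
Insert this in \eqref{eq:Lhat}, with $d\fm^+=Y\Phi(\beta)\,d\beta$, and use
\eqref{eq:L1} in the base $B$. The integral of $\widehat\varpi$ over our arcs
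is then at most
\begin{equation}\label{eq:step1}
 3^nX^{\alpha'+o(1)}\sup_{\beta\in\T}\sum_{\theta\in\Theta}\Phi(\theta^*+\beta).
\end{equation}

\medskip\noindent\textbf{Step 2: A tree of leading digits.}
Let $L$ be minimal with $B^L\ge4BH^4$; then $L<n$ for large $X$. For
$L\le l\le n$ put $\Theta_l=B^{n-l}\Theta\subset\T$. We regard
$\omega\in\Theta_{l+1}$ as a child of $B\omega\in\Theta_l$. The first $l$
digits of $\theta^*$ are the first $l$ digits of $B^{n-l}\theta$ in the
opposite order. So they are determined by the ancestor of $\theta$ in
$\Theta_l$.

Every point of $\Theta_l$ has the form $r+s/B^l$, where
$r=B^{n-l}a/(q_0d)$. Distinct values of $r\in\T$ are $H^{-3}$-separated,
whereas two of the shifts differ by at most $2BH/B^l\le H^{-3}/2$. Hence the
point determines $r$ and $s$, and $\Theta_l$ is $B^{-l}$-separated. In
particular, different points of $\Theta_L$ give different strings of $L$
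leading digits of $\theta^*$.

Suppose that two elements of $\Theta$ have the same ancestor in $\Theta_l$.
They have the same $s$, and their difference is annihilated by a power of $B$.
It therefore lies in $\mathcal G=q_0^{-1}\Z/\Z$. Their ancestors in
$\Theta_{l+1}$ differ by an element of the kernel of multiplication by $B$ on
$B^{n-l-1}\mathcal G$. This kernel is $m_l^{-1}\Z/\Z$, where
\[
 m_l=\frac{|B^{n-l-1}\mathcal G|}{|B^{n-l}\mathcal G|},\qquad m_l\mid B,
 \qquad\prod_lm_l\le q_0 .
\]
The first digits of distinct children thus differ by nonzero multiples of
$B/m_l$. The corresponding truncations of $\theta^*$ to $l+1$ digits are
$1/(m_lB^l)$-separated and lie in an arc of length $B^{-l}$. Each is within
$B^{-l-1}\le1/(m_lB^l)$ of $\theta^*$.

\medskip\noindent\textbf{Step 3: Summation over the tree.}
Since $B^{n-1}\le X<Y$ and $0\le\psi\le1$,
\[
 \Phi\le\Phi_{1,B^L}\prod_{l=L}^{n-2}\Phi_{B^l,\,m_lB^l}.
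\]
We sum over the tree, starting from the leaves. The last level costs a factor
at most $B$. For $l\le n-2$, Lemma~\ref{lem:sampling} bounds the sum over the
children of a point of $\Theta_l$ by $O_b(m_l^\alpha)$. It also bounds the sum
over $\Theta_L$ by $O_b(B^{L\alpha})$. Hence, uniformly in $\beta$,
\[
 \sum_{\theta\in\Theta}\Phi(\theta^*+\beta)
 \le B\cdot O_b(1)^n(B^Lq_0)^\alpha\ll_BO_b(1)^nH^{5\alpha}.
\]
Together with \eqref{eq:step1}, this proves \eqref{eq:goal}.
\end{proof}

\section{Evaluation of the sieve constant}\label{app:constant}

Put $\mathsf A(s)=s\mathsf F(s)/(2e^\gamma)$. Then $\mathsf A(s)=1$ for
$s\le3$. For $3\le s\le4$,
\[
 0\le\mathsf A'(s)=\frac{\log(s-2)}{s-1}\le\frac{s-3}2,
 \qquad\text{so}\qquad 0\le\mathsf A(s)-1\le\frac{(s-3)^2}4 .
\]
Also $5\mathsf f(5)=\int_1^4\mathsf F(s)\,ds$. After the substitution
$s=5-10u$, the first two terms of \eqref{eq:C} equal four times
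\begin{align*}
 \int_1^4\frac{\mathsf A(s)}s\,ds
 -\frac12\int_{5/3}^4\frac{5\mathsf A(s)}{s(5-s)}\,ds
 &=\log4-\frac12\log8-\int_3^4(\mathsf A(s)-1)\frac{2s-5}{2s(5-s)}\,ds\\
 &\ge\frac12\log2-\frac38\cdot\frac1{12}>0.3153 .
\end{align*}
By concavity, $\log(2-3u)\le\log\frac32+\frac13-2u$. Therefore
\[
 \int_{1/10}^{1/3}\frac{\log(2-3u)}{u(1-u)^2}\,du
 \le\Bigl(\log\frac32+\frac13\Bigr)\Bigl(\log\frac92+\frac7{18}\Bigr)-\frac79
 <0.6208 .
\]
Hence $\mathfrak C>4(0.3153)-2(0.6208)>0.019$.

\end{document}
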